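\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\U}{\mathcal U}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\br}[2]{\langle #1,#2\rangle}
\newcommand{\Norm}{|\mkern-2mu|\mkern-2mu|}
\numberwithin{equation}{section}

\begin{document}

\title[Bad projections and $\ell_1$-types]
{Bad projections, the diametral diameter two property, and $\ell_1$-types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Banach space in which $\|\Id-P\|\ge2$ for all rank-one
projections $P$ has the diametral diameter two property. This answers a
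question of Becerra Guerrero, L\'opez-P\'erez and Rueda Zoca. The same
spaces are characterised by the inequality $\|\Id+T\|\ge1+v(T)$ for weakly
compact operators, where $v$ is the numerical radius. We also construct a
reflexive space in which every equivalent norm admits a spreading model
isometric to $\ell_1$. Hence Milman's problem on $2$-rotund renormings has
a negative answer for nonseparable spaces.
\end{abstract}

\maketitle

\section{Introduction}

Kadets, Shepelska and Werner \cite{KSW} showed that a separable Banach space
$X$ has thickness $2$, or equivalently the almost Daugavet property, exactly
when its unit ball $B_X$ contains a \emph{canonical $\ell_1$-type sequence},
that is, a sequence $(e_n)$ with
\begin{equation}\label{type}
\lim_{n\to\infty}\|x+e_n\|=\|x\|+1\qquad\text{for all }x\in X.
\end{equation}
Such a sequence exists in some equivalent norm precisely when $X$ contains
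$\ell_1$; see \cite{KSW} and Godefroy \cite{God}.

We settle two problems about weaker forms of \eqref{type}. In the first, $x$
is confined to a line and the $e_n$ have to approach a unit vector of that
line weakly. In the second, $x$ runs through the sequence itself. All spaces
are real and nonzero. We write
\[
\Pi(X)=\{(x,x^*)\in S_X\times S_{X^*}\colon x^*(x)=1\},
\]
and $v(T)=\sup\{|x^*(Tx)|\colon (x,x^*)\in\Pi(X)\}$ is the numerical radius
of an operator $T$ on $X$.

\begin{theorem}\label{th1}
The following assertions about a Banach space $X$ are equivalent.
\begin{itemize}
\item[(a)] $\|\Id-P\|\ge2$ for every rank-one projection $P$ on $X$.
\item[(b)] For every $(x,x^*)\in\Pi(X)$ there are nets $(y_i)\subset B_X$ and
$(y_i^*)\subset B_{X^*}$ such that $y_i\to x$ weakly, $y_i^*\to x^*$
weak$^*$, and $y_i^*(y_i)\to-1$.
\item[(c)] If $W$ is a relatively weakly open subset of $B_X$ and
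$x\in W\cap S_X$, then $\sup_{y\in W}\|x-y\|=2$.
\item[(d)] If $C$ is a convex combination of relatively weakly open subsets
of $B_X$ and $x\in C\cap S_X$, then $\sup_{y\in C}\|x-y\|=2$.
\item[(e)] Every weakly compact operator $T$ on $X$ satisfies
\begin{equation}\label{numD}
\|\Id+T\|\ge1+v(T).
\end{equation}
\end{itemize}
\end{theorem}

\begin{theorem}\label{th2}
There is a reflexive Banach space $X$ of density $\aleph_1$ with the
following property. For every equivalent norm $\Norm\cdot\Norm$ on $X$
there is a weakly null sequence $(e_n)$ such that
\begin{equation}\label{spread}
\Bigl(1-\frac1k\Bigr)\sum_{i=1}^k|b_i|\le
\Norm\sum_{i=1}^k b_ie_{n_i}\Norm\le
\Bigl(1+\frac1k\Bigr)\sum_{i=1}^k|b_i|
\end{equation}
for all $k\le n_1<\dots<n_k$ and all scalars $b_i$. In particular, $X$ has
no equivalent $2$-rotund norm.
\end{theorem}

Spaces satisfying (a) are the \emph{spaces with bad projections} of Ivakhno
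and Kadets \cite{IK}. They proved that (a) is the version of (c) in which
$W$ is a slice. That version is now called the \emph{diametral local
diameter two property}. The class contains all spaces with the Daugavet
property of \cite{KSSW}. It is strictly larger, since it is stable under
$\ell_2$-sums \cite{IK}.

Condition (c) is the \emph{diametral diameter two property}. It was
introduced by Becerra Guerrero, L\'opez-P\'erez and Rueda Zoca \cite{BLR},
who asked whether it follows from (a). To our knowledge it was not even
known whether (a) forces nonempty relatively weakly open subsets of $B_X$ to
have diameter $2$; see \cite{MPR}, and \cite{GMR} for recent work on
neighbouring properties. Condition (d) formally contains the
\emph{restricted diametral strong diameter two property} studied in
\cite{MPR}. Thus these three diametral properties coincide. The remaining
one, the unrestricted strong property, is the Daugavet property by a theorem
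of Kadets \cite{Kad}. The implication (a)$\Rightarrow$(c) is a global
phenomenon: its analogue for a single point $x$ is false \cite{MPR}.

Condition (b) is a local form of \eqref{type}, for it gives
$\lim_i\|z\pm y_i\|=\|z\|+1$ for every $z$ with $x^*(z)=\|z\|$. Condition
(e) is the counterpart of the theorem from \cite{KSSW} that the Daugavet
equation passes from rank-one to weakly compact operators.

For the Daugavet property, the step from slices to weakly open sets is
Shvydkoy's lemma \cite{Shv}. One finds a convex combination of slices inside
the open set and treats the slices one after another. This does not work
under (a), which gives no information about slices that miss the point $x$.
We also proceed one piece at a time, but we stay inside faces of an
ultrapower. The pieces are extreme points of finite-dimensional images of
these faces, and they are chosen anew after each step.

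Theorem~\ref{th2} concerns a question of Milman \cite{Mil}. A norm is
\emph{$2$-rotund} if every sequence of unit vectors with
$\lim_{m,n}\|x_m+x_n\|=2$ converges. Such a norm forces reflexivity, and
Milman asked whether every reflexive space can be given one. Odell and
Schlumprecht \cite{OS} proved this for separable spaces, so the density in
Theorem~\ref{th2} is the least possible. H\'ajek and Johanis \cite{HJ}
proved the variant with weak convergence for all reflexive spaces. Positive
answers for some nonseparable classes were obtained by Dilworth, Kutzarova
and Motakis \cite{DK,DKM}. As far as we know, the general case had remained
open.

Section~2 contains the main construction. Theorem~\ref{th1} and its
consequences are derived in Section~3. Section~4, which is independent of
the other two, proves Theorem~\ref{th2}.

\section{Norming pairs in ultrapowers}

In this section $X$ satisfies condition (a). Fix a free ultrafilter $\U$ on
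$\N$. The ultrapowers $X_\U$ and $(X^*)_\U$ are in duality by means of
$\lim_\U x_n^*(x_n)$. We let $(E,F)$ stand for \emph{either} of the ordered
pairs
\[
\bigl(X_\U,(X^*)_\U\bigr),\qquad\bigl((X^*)_\U,X_\U\bigr),
\]
and write $\br{x}{f}$ for the pairing of $x\in E$ and $f\in F$. All the
statements below hold for both choices. Elements of either space are
regarded as functionals on the other one. Elements of the unit balls will be
represented by sequences in the unit balls. For $x\in S_E$ put
\[
D(x)=\{f\in B_F\colon\br{x}{f}=1\}.
\]
Choosing almost norming elements coordinatewise shows that
$D(x)\ne\emptyset$.

The first lemma is the usual saturation property of ultrapowers.

\begin{lemma}\label{sat}
Fix finitely many elements of $E$ and $F$, called parameters. Let
$(\tau_j)$ be a sequence in $B_E^p\times B_F^q$. Suppose that every pairing
between two entries of $\tau_j$, or between an entry and a parameter,
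converges as $j\to\infty$. Then there is $\tau\in B_E^p\times B_F^q$ for
which these pairings equal their limits.
\end{lemma}

\begin{proof}
Let $A_j$ be the set of $n$ such that each of the pairings for $\tau_j$,
computed in the $n$-th coordinate, is within $1/j$ of its value. Then
$A_j\in\U$. Let $j(n)$ be the largest $j\le n$ with $n\in A_j$, and
$j(n)=1$ if there is none. Then $j(n)\to\infty$ along $\U$. Take the $n$-th
coordinate of $\tau$ to be that of $\tau_{j(n)}$.
\end{proof}

The hypothesis on $X$ enters only through the next lemma, which is the
computation behind the slice characterisations in \cite{KSSW,IK}. It
matters that the errors are of first order in $1-\rho$.

\begin{lemma}\label{basic}
Let $u\in B_E$, $f\in B_F$ and $\rho=\br{u}{f}>0$. Then there are
$y\in B_E$ and $g\in B_F$ with
\[
\br{y}{f}\ge\rho,\qquad\br{u}{g}\ge\rho,\qquad\br{y}{g}\le-2+1/\rho.
\]
\end{lemma}

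\begin{proof}
The statement is symmetric, so let $E=X_\U$, $u=(u_n)$ and $f=(f_n)$. For
$\U$-almost all $n$ the operator $f_n\otimes u_n/f_n(u_n)$ is a rank-one
projection. Applying (a) in each such coordinate gives $y\in B_E$ and
$h\in B_F$ with
\[
\br{y}{h}-\br{y}{f}\br{u}{h}/\rho\ge2.
\]
Hence $-\br{y}{f}\br{u}{h}\ge\rho$ and $\br{y}{h}\ge2-1/\rho$. Replacing
$(y,h)$ by $(-y,-h)$ if necessary, we may assume $\br{y}{f}>0$. Then $y$ and
$g=-h$ are as required.
\end{proof}

For $x\in S_E$ and a finite-dimensional subspace $N\subset E$ let
\[
K(x,N)=\{f|_N\colon f\in D(x)\}\subset N^*.
\]
This set is nonempty and convex, and it is compact by Lemma~\ref{sat}.

\begin{lemma}\label{tilt}
Let $k\in K(x,N)$ be exposed by $w\in N$, and put $m=k(w)$. Then the
following hold as $t\to0^+$.
\begin{itemize}
\item[(i)] If $g_t\in B_F$ and $\br{x+tw}{g_t}\ge1+tm-o(t)$, then
$g_t|_N\to k$.
\item[(ii)] $\|x+tw\|=1+tm+o(t)$.
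\end{itemize}
\end{lemma}

\begin{proof}
(i) The assumption gives $\br{x}{g_t}\to1$. Since $\br{x}{g_t}\le1$, it also
gives $\br{w}{g_t}\ge m-o(1)$. By Lemma~\ref{sat}, every cluster point of
$g_t|_N$ belongs to $K(x,N)$. Its value at $w$ is at least $m$, so it
equals~$k$.

(ii) An element of $D(x)$ that extends $k$ shows that $\|x+tw\|\ge1+tm$.
Choose $g_t\in B_F$ with $\br{x+tw}{g_t}=\|x+tw\|$. By (i),
$\|x+tw\|\le1+t\br{w}{g_t}=1+tm+o(t)$.
\end{proof}

\begin{definition}\label{star}
Let $M\subset F$ be a finite-dimensional subspace. We say that $(E,F)$ has
property $(*_M)$ if the following holds. Given $x\in S_E$, a
finite-dimensional subspace $N\subset E$, an extreme point $k$ of $K(x,N)$
and a finite set $B\subset D(x)$, there are $y\in B_E$ and $g\in B_F$ with
\[
y|_M=x|_M,\qquad g|_N=k,\qquad\br{y}{g}=-1,\qquad
\br{y}{b}=1\ \ (b\in B).
\]
\end{definition}

It suffices to check this for exposed points $k$. Indeed, every extreme
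point of $K(x,N)$ is a limit of exposed points by Straszewicz's theorem, and
Lemma~\ref{sat} lets us pass to the limit.

\begin{lemma}\label{zero}
The pair $(E,F)$ has property $(*_{\{0\}})$.
\end{lemma}

\begin{proof}
Let $x$, $N$ and $B$ be given, and let $k$ be exposed by $w\in N$, with
$m=k(w)$. Choose $f_0\in D(x)$ with $f_0|_N=k$. We may assume that $B$ is
nonempty. Let $\bar b$ be the arithmetic mean of its elements. For small
$t>0$ put
\[
u_t=\frac{x+tw}{\|x+tw\|},\qquad f_t=(1-t)f_0+t\bar b.
\]
Since $\br{x}{f_t}=1$, we have $\br{x+tw}{f_t}=1+tm+O(t^2)$. So
Lemma~\ref{tilt}(ii) gives
\[
\rho_t:=\br{u_t}{f_t}=1-o(t).
\]
Apply Lemma~\ref{basic} to $u_t$ and $f_t$ to obtain $y_t$ and $g_t$. Then
$\br{y_t}{g_t}\to-1$. Further,
\[
1-t+t\br{y_t}{\bar b}\ge\br{y_t}{f_t}\ge1-o(t).
\]
Thus $\br{y_t}{\bar b}\to1$, and hence $\br{y_t}{b}\to1$ for each $b\in B$.
Finally,
\[
\br{x+tw}{g_t}\ge\rho_t\|x+tw\|=1+tm-o(t),
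\]
so $g_t|_N\to k$ by Lemma~\ref{tilt}(i). Lemma~\ref{sat} now provides $y$
and~$g$.
\end{proof}

An exhaustion argument removes the restriction to extreme points.

\begin{lemma}\label{exh}
Suppose that $(E,F)$ has property $(*_M)$. Let $x\in S_E$ and $f\in D(x)$,
and let $N\subset E$ be finite-dimensional. Then there are $y\in B_E$ and
$g\in B_F$ with
\[
y|_M=x|_M,\qquad g|_N=f|_N,\qquad\br{y}{f}=1,\qquad\br{y}{g}=-1.
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of $\lambda\in[0,1]$ for which there are $y\in B_E$
and $g,h\in B_F$ such that
\begin{gather}
y|_M=x|_M,\qquad\br{y}{f}=\br{y}{h}=1,\qquad\br{y}{g}=-1,\label{c1}\\
(\lambda g+(1-\lambda)h)|_N=f|_N.\label{c2}
\end{gather}
The choice $y=x$, $g=-f$, $h=f$ shows that $0\in\Lambda$. By
Lemma~\ref{sat}, $\Lambda$ is closed. Let $\lambda=\max\Lambda$, with
corresponding $y,g,h$. We have to show that $\lambda=1$.

Assume $\lambda<1$. The point $h|_N$ lies in the finite-dimensional compact
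convex set $K(y,N)$. By Minkowski's theorem it can be written as
\[
h|_N=\theta k+(1-\theta)h'|_N,
\]
where $0<\theta\le1$, $k$ is an extreme point of $K(y,N)$, and $h'\in D(y)$.
Apply $(*_M)$ at the point $y$, with this $k$ and with
$B=\{f,-g,h'\}\subset D(y)$. We obtain $y'\in B_E$ and $g_1\in B_F$ such
that $y'|_M=x|_M$, $g_1|_N=k$, and
\[
\br{y'}{f}=\br{y'}{h'}=1,\qquad\br{y'}{g}=\br{y'}{g_1}=-1.
\]
Put
\[
\lambda'=\lambda+(1-\lambda)\theta,\qquad
g'=\frac{\lambda g+(1-\lambda)\theta g_1}{\lambda'}\in B_F.
\]
Since $1-\lambda'=(1-\lambda)(1-\theta)$, the elements $y',g',h'$ satisfy
\eqref{c1} and \eqref{c2} with $\lambda'$ in place of $\lambda$. As
$\lambda'>\lambda$, this is a contradiction.
\end{proof}

So far we control one of the two variables. We use this, with the roles of
$E$ and $F$ exchanged, to control both.

\begin{prop}\label{main}
Let $x\in S_E$ and $f\in D(x)$, and let $M\subset F$ and $N\subset E$ be
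finite-dimensional subspaces. Then there are $y\in B_E$ and $g\in B_F$ with
\[
y|_M=x|_M,\qquad g|_N=f|_N,\qquad\br{y}{g}=-1.
\]
\end{prop}

\begin{proof}
Lemmas~\ref{zero} and~\ref{exh}, applied to the pair $(F,E)$, give the
following. For every $u\in S_E$ and every finite-dimensional $M'\subset F$
there are $y\in B_E$ and $g\in B_F$ with
\begin{equation}\label{oneside}
y|_{M'}=u|_{M'},\qquad\br{u}{g}=1,\qquad\br{y}{g}=-1.
\end{equation}

By Lemma~\ref{exh} it is enough to verify $(*_M)$ for $(E,F)$. Let $x$, $N$
and $B$ be as in Definition~\ref{star}, and let $k\in K(x,N)$ be exposed by
$w\in N$. Use \eqref{oneside} with $u=u_t=(x+tw)/\|x+tw\|$ and
$M'=\lin(M\cup B)$, and call the resulting elements $y_t$ and $g_t$.

As $t\to0^+$ we have $u_t\to x$. Hence $y_t|_M\to x|_M$ and
$\br{y_t}{b}\to1$ for $b\in B$. Moreover $\br{x+tw}{g_t}=\|x+tw\|$, so
$g_t|_N\to k$ by Lemma~\ref{tilt}. Since $\br{y_t}{g_t}=-1$ for all $t$,
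Lemma~\ref{sat} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{th1}}

We take $E=X_\U$ and $F=(X^*)_\U$, and identify $X$ and $X^*$ with the
constant sequences.

\begin{prop}\label{abd}
Condition {\rm(a)} implies {\rm(b)} and {\rm(d)}.
\end{prop}

\begin{proof}
Let $(x,x^*)\in\Pi(X)$. Given finite-dimensional subspaces $M\subset X^*$
and $N\subset X$ and given $\eps>0$, apply Proposition~\ref{main} and pass
to a suitable coordinate. This yields $y\in B_X$ and $y^*\in B_{X^*}$ with
\[
\|(y-x)|_M\|<\eps,\qquad\|(y^*-x^*)|_N\|<\eps,\qquad y^*(y)<-1+\eps.
\]
Indexing these elements by $(M,N,\eps)$ gives the nets in (b).

For (d), let $C=\sum_{j=1}^r\lambda_jW_j$ with $\lambda_j>0$, and let
$x=\sum_j\lambda_jx_j\in S_X$ with $x_j\in W_j$. Choose a finite-dimensional
$M\subset X^*$ and $\delta>0$ such that, for each $j$, the set $W_j$
contains every $z\in B_X$ with $\|(z-x_j)|_M\|<\delta$. Let
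$g_0\in S_{X^*}$ norm $x$. Then $g_0(x_j)=1$ for all $j$.

For $j=1,\dots,r$ in turn, apply Proposition~\ref{main} to $x_j$ and
$g_{j-1}\in D(x_j)$, with the subspaces $M$ and
\[
N=\lin\{x_1,\dots,x_r,y_1,\dots,y_{j-1}\}.
\]
Call the resulting elements $y_j$ and $g_j$. Since $g_j$ agrees with
$g_{j-1}$ on $N$, it norms all of $x_1,\dots,x_r$, so the recursion can
continue. In the end $y_j|_M=x_j|_M$, $\br{x_j}{g_r}=1$ and
$\br{y_j}{g_r}=-1$ for all $j$. Thus $y=\sum_j\lambda_jy_j$ satisfies
$\|x-y\|=2$ in $X_\U$. Since $\U$-almost all coordinates of $y$ belong to
$C$, (d) follows.
\end{proof}

An operator $T$ is a \emph{strong Radon--Nikod\'ym operator} if the closure
of $T(B_X)$ has the Radon--Nikod\'ym property. In that case every nonempty
subset of $T(B_X)$ has nonempty slices of arbitrarily small diameter. All
weakly compact operators are of this kind; see \cite{Bou}. So the next
result contains the implication (b)$\Rightarrow$(e).

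\begin{prop}\label{be}
If $X$ satisfies {\rm(b)}, then \eqref{numD} holds for every strong
Radon--Nikod\'ym operator $T$ on $X$.
\end{prop}

\begin{proof}
Let $(x_0,x_0^*)\in\Pi(X)$. Evaluating at this pair gives
$\|\Id+T\|\ge1+x_0^*(Tx_0)$. It therefore suffices to prove
\begin{equation}\label{minus}
\|\Id-T\|\ge1+x_0^*(Tx_0)
\end{equation}
for all strong Radon--Nikod\'ym operators, and to apply this to $-T$.

Fix $\eps>0$. Let $A$ be the set of $x\in S_X$ such that
$x_0^*(Tx)>x_0^*(Tx_0)-\eps$ and $(x,x^*)\in\Pi(X)$ for some $x^*$ with
$\|x^*-x_0^*\|<\eps$. Then $x_0\in A$. Choose an open half-space
$H\subset X$ such that $T(A)\cap H$ is nonempty and has diameter less than
$\eps$. Pick $x\in A$ with $Tx\in H$, and let $x^*$ be as in the definition
of $A$. Take nets $(y_i)$ and $(y_i^*)$ for $(x,x^*)$ from (b).

We have $x^*(y_i)\to1$. By the Bishop--Phelps--Bollob\'as theorem
\cite{Bol} there are $(z_i,z_i^*)\in\Pi(X)$ with $\|z_i-y_i\|\to0$ and
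$\|z_i^*-x^*\|\to0$. In particular $z_i\to x$ weakly. Hence eventually
$z_i\in A$ and $Tz_i\in H$, and so $\limsup_i\|Ty_i-Tx\|\le\eps$. Since
$y_i^*(Tx)\to x^*(Tx)$, it follows that
\begin{align*}
\|\Id-T\|&\ge\limsup_i y_i^*(Ty_i-y_i)\ge x^*(Tx)-\eps+1\\
&\ge1+x_0^*(Tx_0)-(2+\|T\|)\eps.
\end{align*}
Letting $\eps\to0$ gives \eqref{minus}.
\end{proof}

The remaining implications are immediate. Condition (c) is a special case of
(d). Let $P$ be a rank-one projection and let $x\in S_X$ lie in its range.
Under (c) there is a net $(y_i)\subset B_X$ tending weakly to $x$ with
$\|y_i-x\|\to2$. Then $Py_i\to x$ in norm, so $\|\Id-P\|\ge2$. Under (e) the
same conclusion follows from $v(-P)\ge1$. This proves Theorem~\ref{th1}.

\begin{cor}\label{cor1}
Let $X$ be a space with bad projections. Then every nonempty relatively
weakly open subset of $B_X$ has diameter $2$. In particular, $X$ fails the
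convex point of continuity property. Moreover, if $V\subset B_{X^*}$ is
relatively weak$^*$ open and $x^*\in V\cap S_{X^*}$, then
$\sup_{y^*\in V}\|x^*-y^*\|=2$.
\end{cor}

\begin{proof}
By (c), $X$ is infinite-dimensional. So every nonempty relatively weakly
open subset of $B_X$ meets $S_X$, and (c) gives the first claim. For the
last one, choose $x\in S_{X_\U}$ with $\br{x}{x^*}=1$. Apply
Proposition~\ref{main} with $M=\lin\{x^*\}$ and with $N\subset X$ spanned by
the vectors defining a basic neighbourhood of $x^*$ in $V$. Then
$\br{y}{x^*-g}=2$, and $\U$-almost all coordinates of $g$ lie in $V$.
\end{proof}

A space has the \emph{alternative Daugavet property} \cite{MO} if
$v(T)=\|T\|$ for all rank-one operators $T$. Theorem~\ref{th1} shows that
this is exactly what bad projections lack in order to give the Daugavet
property.

\begin{cor}\label{cor2}
A Banach space has the Daugavet property if and only if it has bad
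projections and the alternative Daugavet property.
\end{cor}

\begin{proof}
The two properties and (e) give $\|\Id+T\|\ge1+\|T\|$ for rank-one $T$.
Conversely, the Daugavet property gives $\|\Id-P\|=1+\|P\|\ge2$ for rank-one
projections, and it implies the alternative Daugavet property \cite{MO}.
\end{proof}

Spaces of thickness $2$ contain $\ell_1$. We do not know whether the same is
true for spaces with bad projections.

\section{Proof of Theorem \ref{th2}}

The proof combines James's blocking argument \cite{Jam} with the fact that a
monotone real function on $\omega_1$ is eventually constant. Related ordinal
moduli were used in \cite{OTW} to study distortion. Reflexive spaces built
from compact families of finite sets are a familiar source of nonseparable
counterexamples; see \cite{KT}.

We need the Schreier families $\mathcal S_\alpha$, $\alpha<\omega_1$, of
finite subsets of $\N$. They have the following standard properties
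\cite{AA,OTW}.
\begin{itemize}
\item[(S1)] $\mathcal S_\alpha$ contains the singletons and is closed under
taking subsets. No infinite set has all its finite subsets in
$\mathcal S_\alpha$.
\item[(S2)] If $A_1,\dots,A_k\in\mathcal S_\alpha$ are nonempty,
$k\le\min A_1$ and $\max A_i<\min A_{i+1}$ for $i<k$, then
$A_1\cup\dots\cup A_k\in\mathcal S_{\alpha+1}$.
\item[(S3)] For $\alpha<\beta$ there is $k$ such that every
$A\in\mathcal S_\alpha$ with $\min A\ge k$ belongs to $\mathcal S_\beta$.
\end{itemize}

Let $\Gamma=\omega_1\times\N$ and let $\pi\colon\Gamma\to\N$ be the second
projection. Call a finite set $s\subset\Gamma$ \emph{$\alpha$-admissible} if
$\pi$ is injective on $s$ and $\pi(s)\in\mathcal S_\alpha$. For each
$\gamma<\omega_1$ choose finite sets
$\{0\}\subset I(\gamma,1)\subset I(\gamma,2)\subset\dots$ with union
$[0,\gamma]$. Put
\[
\Gamma_\alpha=\{t\in\Gamma\colon\alpha\in I(t)\},
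\]
and let $\mathcal F$ consist of all $s$ that, for some $\alpha<\omega_1$,
are $\alpha$-admissible subsets of $\Gamma_\alpha$. This family contains the
singletons and is closed under taking subsets.

\begin{lemma}\label{space}
There are a reflexive space $X$ of density $\aleph_1$ and a bounded family
$(x_t)_{t\in\Gamma}$ in $X$ such that
$(x^*(x_t))_{t\in\Gamma}\in c_0(\Gamma)$ for each $x^*\in X^*$, and
\begin{equation}\label{lower}
\Bigl\|\sum_{t\in s}a_tx_t\Bigr\|\ge\sum_{t\in s}|a_t|
\qquad\text{for all }s\in\mathcal F\text{ and all scalars }a_t.
\end{equation}
\end{lemma}

\begin{proof}
First, there is no sequence $(t_j)$ of distinct points with
$\{t_1,\dots,t_j\}\in\mathcal F$ for all $j$. Otherwise the ordinals
witnessing these memberships would all lie in the finite set $I(t_1)$, so
one of them, say $\alpha$, would occur infinitely often. All finite subsets
of the infinite set $\{\pi(t_j)\colon j\in\N\}$ would then belong to
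$\mathcal S_\alpha$, contrary to (S1).

It follows that
\[
K=\{z\in\{-1,0,1\}^\Gamma\colon\operatorname{supp}z\in\mathcal F\}
\]
is pointwise compact. Being bounded, it is weakly compact in $c_0(\Gamma)$.
By the theorem of Davis, Figiel, Johnson and Pe{\l}czy\'nski \cite{DFJP},
there are a reflexive space $R$ and a bounded operator
$J\colon R\to c_0(\Gamma)$ with $K\subset J(B_R)$.

Define $x_t\in R^*$ by $x_t(r)=(Jr)(t)$, and let $X$ be the closed linear
span of the $x_t$. Then $X$ is reflexive and $\|x_t\|\le\|J\|$. Every
$x^*\in X^*$ is given by some $r\in R$, so
$(x^*(x_t))_t=Jr\in c_0(\Gamma)$. Testing on preimages of elements of $K$
gives \eqref{lower}. It also gives $\|x_t-x_{t'}\|\ge1$ for $t\ne t'$, so
$X$ has density $\aleph_1$.
\end{proof}

We show that this space $X$ has the property claimed in Theorem~\ref{th2}.
Let $\Norm\cdot\Norm$ be an equivalent norm. Choose $c,C>0$ with
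$\Norm\cdot\Norm\ge c\|\cdot\|$ and $\Norm x_t\Norm\le C$ for all $t$.

Let $\mathcal B$ be the family of finite intersections of the sets
$\Gamma_\alpha$, $\alpha<\omega_1$, and $\{t\colon\pi(t)\ge k\}$, $k\in\N$.
No such intersection is empty: it contains $(\gamma,n)$ if $\gamma$
dominates the finitely many ordinals involved and $n$ is large. For
$\alpha<\omega_1$ and $U\in\mathcal B$ define
\[
m(\alpha,U)=\inf\Bigl\{\Norm\sum_{t\in s}a_tx_t\Norm\colon
s\subset U\text{ is $\alpha$-admissible},\ \sum_{t\in s}|a_t|=1\Bigr\}.
\]
This number does not decrease when $U$ shrinks. Put
\[
m(\alpha)=\sup_{U\in\mathcal B}m(\alpha,U).
\]
Singletons show that $m(\alpha)\le C$, and \eqref{lower} shows that
$m(\alpha)\ge m(\alpha,\Gamma_\alpha)\ge c$.

If $\alpha<\beta$, then (S3) gives $m(\beta,U)\le m(\alpha,U)$ for all
sufficiently small $U\in\mathcal B$. Thus $\alpha\mapsto m(\alpha)$ is
nonincreasing on $\omega_1$. The real line does not contain uncountably many
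disjoint nonempty open intervals, so there is an $\alpha$ with
\[
m(\alpha)=m(\alpha+1)=:m>0.
\]

Choose $U_1\supset U_2\supset\dots$ in $\mathcal B$ with
$m(\alpha+1,U_k)\ge(1-1/k)m$. Since $m(\alpha,U)\le m$ for every
$U\in\mathcal B$, we can recursively choose nonempty $\alpha$-admissible
sets $s_k\subset U_k$ with $\max\pi(s_k)<\min\pi(s_{k+1})$, together with
vectors
\[
y_k=\sum_{t\in s_k}a_tx_t,\qquad\sum_{t\in s_k}|a_t|=1,\qquad
\Norm y_k\Norm\le\Bigl(1+\frac1k\Bigr)m.
\]
Note that $\min\pi(s_k)\ge k$. Put $e_k=y_k/m$. The sets $s_k$ are pairwise
disjoint, so $(e_k)$ is weakly null by Lemma~\ref{space}.

Let $k\le n_1<\dots<n_k$. The upper estimate in \eqref{spread} is the
triangle inequality. By (S2), $s_{n_1}\cup\dots\cup s_{n_k}$ is an
$(\alpha+1)$-admissible subset of $U_k$. Therefore
\[
\Norm\sum_{i=1}^kb_iy_{n_i}\Norm\ge m(\alpha+1,U_k)\sum_{i=1}^k|b_i|
\ge\Bigl(1-\frac1k\Bigr)m\sum_{i=1}^k|b_i|,
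\]
which is the lower estimate.

Taking all but one or two of the $b_i$ equal to zero in \eqref{spread}, we
get $\Norm e_n\Norm\to1$ and $\Norm e_j+e_n\Norm\to2$ as $j,n\to\infty$.
After normalisation, $(e_n)$ is a weakly null sequence of unit vectors with
the same limit property, and it does not converge in norm. Hence
$\Norm\cdot\Norm$ is not $2$-rotund. This completes the proof of
Theorem~\ref{th2}.

\end{document}
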